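\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ov}{\overline}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\Db}{\bar D}
\begin{document}

\title{Complete Factorization of Equations of Motion\\
for Domain Wall Junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study static solutions that depend on two spatial coordinates, in
Wess-Zumino models with one complex field and an arbitrary holomorphic
superpotential. We prove that a bounded nonconstant solution is linearly
stable if and only if it obeys a first order Bogomol'nyi equation. Junctions
of three domains obey such an equation with no stability assumption. We then
classify the stable solutions. Besides flat walls, there is one family with
$\ell-3$ shape moduli for each convex polygon of $\ell$ vacua that lifts from
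the plane of the superpotential to field space. We list these families for
models with $Z_N$ symmetry.

\vspace{12pt}
\centerline{PACS numbers: 11.27.+d, 11.30.Pb, 02.30.Jr}
\end{abstract}

Domain walls can meet at junctions when a theory has three or more degenerate
vacua. In Wess-Zumino models a junction may solve a first order equation, and
it is then a Bogomol'nyi-Prasad-Sommerfield (BPS) state that keeps one quarter
of the supersymmetry \cite{gt,cht}. The same equation describes the instantons
of two-dimensional Landau-Ginzburg models, whose boundary conditions are
encoded in convex polygons of critical values of the superpotential
\cite{gmw}.

It is natural to ask how much of the second order theory the first order
equation captures. For flat walls and one complex field, Bazeia, Menezes and
Santos \cite{bms} showed that it captures every solution that starts at a
vacuum; see Ref.~\cite{cy} for several real fields. In the plane, vacuum
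boundary conditions do not suffice, since even the $\phi^4$ model has a
non-BPS solution made of two crossing walls \cite{dfp}. In the $Z_N$ model,
Refs.~\cite{sv,bv} found numerically that several junctions are BPS. Binosi and
ter Veldhuis \cite{bv} conjectured that all the candidate BPS junctions of that
model exist, and left open whether one of their non-BPS junctions is
metastable. Periodic networks of almost BPS junctions were studied in
Ref.~\cite{saf}.

The same problem appears in the theory of phase transitions, where triple
junctions \cite{tri} and, for some potentials, quadruple junctions \cite{afg}
have been constructed variationally. Geng \cite{geng} classified the energy
minimizers of one particular three-well potential. The closest work to ours is
that of Ao, Fei, Wei and Yan \cite{afwy}. They classified the energy minimizers
and the BPS solutions for quartic superpotentials with three simple vacua,
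pairwise joined by walls and with noncollinear critical values. They also
treated Jacobi fields and perturbed potentials, which we do not consider. Both
classifications of solutions of the second order equation assume three vacua,
and minimality against all perturbations of compact support, however large.

In this work we allow any number of vacua, of any multiplicity, and we replace
minimality by linear stability. We first obtain a pointwise gradient bound for
all bounded solutions (A). With it we factorize the equation of motion for
stable solutions, with no condition at infinity (B), and for all triple
junctions (C). Finally we determine all the BPS solutions (D).

We take the Lagrangian density
\be
{\cal L}=\frac12\,\partial_\alpha\ov\varphi\,\partial^\alpha\varphi
-\frac12|f(\varphi)|^2,\qquad f=W',
\ee
with $W$ entire and $f$ not constant. The vacua are the zeros of $f$. We set
$z=x+iy$ and identify plane vectors with complex numbers, so that
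$p\cdot z=\re(\bar pz)$. We also set
\[
D=\partial_x-i\partial_y,\qquad \Db=\partial_x+i\partial_y,\qquad
a=D\varphi,\qquad b=\Db\varphi .
\]
Then $|\nabla\varphi|^2=(|a|^2+|b|^2)/2$, and the Jacobian of $\varphi$ is
$J=(|a|^2-|b|^2)/4$. Static fields obey
\be\label{eom}
\Delta\varphi=\Db a=Db=f\,\ov{f'} .
\ee
The Bogomol'nyi equations are
\be\label{bps}
a=e^{-i\xi}\bar f\qquad\mbox{or}\qquad b=e^{-i\xi}\bar f ,
\ee
with $\xi$ a real constant. The reflection $y\to-y$ exchanges them, and
rotations shift $\xi$. The energy density can be written as \cite{gt,cht}
\be\label{square}
\frac12|\nabla\varphi|^2+\frac12|f|^2=\frac12|a-e^{-i\xi}\bar f|^2
+\re(e^{i\xi}DW)-J .
\ee
The last two terms are total derivatives. Hence a BPS field minimizes the
energy against all perturbations of compact support, and solves
Eq.~(\ref{eom}).

From now on a \emph{solution} is a smooth bounded solution of Eq.~(\ref{eom})
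on the whole plane. We use interior estimates and maximum principles as found in
Ref.~\cite{gtr}. In particular, all derivatives of a solution are bounded, and
any sequence of its translates has a subsequence that converges locally, with
all derivatives, to a solution. We also use the Keller-Osserman estimate
\cite{ko}: if $u\ge0$ obeys $\Delta u\ge cu^\mu$ wherever it is positive in a
disc of radius $\rho$, with $c>0$ and $\mu>1$, then at the center
\be\label{ko}
u\le C(c,\mu)\,\rho^{-2/(\mu-1)} .
\ee
For polynomial $W$ of degree at least three, boundedness is automatic. Indeed,
$\Delta|\varphi|^2\ge2\re(\bar\varphi f\ov{f'})\ge c|\varphi|^4$ wherever
$|\varphi|^2$ exceeds some constant $C_0$, and we can apply Eq.~(\ref{ko}) to
$\max(|\varphi|^2-C_0,0)$ with $\rho\to\infty$.

The argument of Ref.~\cite{bms} rests on the ratio $(d\varphi/dx)/\bar f$ and
on the conserved quantity $|f|^2-|d\varphi/dx|^2$. In the plane there are two
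of each,
\be
R=\frac a{\bar f},\qquad T=\frac b{\bar f},\qquad
S=|f|^2-|a|^2,\qquad \tilde S=|f|^2-|b|^2 .
\ee
Where $f\neq0$, Eq.~(\ref{eom}) gives
\be\label{ratio}
\Db R=\frac{\ov{f'}}{\bar f^{\,2}}\,S,\qquad
DT=\frac{\ov{f'}}{\bar f^{\,2}}\,\tilde S .
\ee
The quantities $S$ and $\tilde S$ are no longer constant, but we shall see that
they are nonnegative. For one real field this is Modica's inequality, and we
borrow the use of translates from its proofs \cite{mod}. For two real fields
and a general potential that inequality is false \cite{smy,sou}.

Differentiating $S$ and using Eq.~(\ref{eom}) we get
\be\label{dS}
DS=f\ov{f'}\,\bar b-\bar a\,Da,\qquad
\Delta S=|f'|^2\,(S+|b|^2)-|Da|^2 ,
\ee
where the two terms containing $f''$ have cancelled. We multiply the second
relation by $|a|^2$ and eliminate $\bar aDa$ with the first. This gives
\be\label{ell}
|a|^2\Delta S+X\cdot\nabla S=|f'|^2\,(\tilde S-S)\,S ,
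\ee
where $X$ is a smooth vector field with
$X\cdot\nabla S=|\nabla S|^2-2\re(\bar ff'b\,DS)$.

Suppose that $\inf\min(S,\tilde S)=-m<0$. After a reflection, if needed, and a
passage to a limit of translates, we have a solution with $S,\tilde S\ge-m$ and
$S(0)=-m$. Let $u=S+m\ge0$. Near a zero of $u$ we have $S<0$, $a\ne0$ and
$\tilde S-S\ge-u$, so
\[
|a|^2\Delta u+X\cdot\nabla u\le|f'|^2|S|\,u .
\]
By the strong maximum principle the zero set of $u$ is open, and therefore
$S\equiv-m$. Now Eq.~(\ref{ell}) says that $|f'|^2J\equiv0$. The zeros of $f'$
are isolated and $\varphi$ is an open map where $J\ne0$, so $J\equiv0$. Thus
$|a|=|b|>0$ and $\tilde S\equiv-m$. The relations $DS=0$ and $\Db\tilde S=0$
read $\bar aDa=\bar bDb$ and $\bar a\Db a=\bar b\Db b$, so $a/b$ is a constant
phase. It follows that $\varphi$ depends on a single Cartesian coordinate $s$,
with $|d\varphi/ds|^2=m+|f|^2$.

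By the Maupertuis principle, this trajectory is a geodesic of the metric
$(m+|f|^2)|d\varphi|^2$ on the $\varphi$ plane, and it has infinite length. The
metric is complete, and its curvature is nonpositive because $\log(m+|f|^2)$ is
subharmonic. By the Cartan-Hadamard theorem the geodesic leaves every compact
set. This contradicts the boundedness of $\varphi$, and proves that
$S,\tilde S\ge0$.

In particular $|\nabla\varphi|\le|f|\le C|\varphi-v|$ for any vacuum $v$, so by
Gronwall's inequality a solution that takes the value $v$ is constant. For a
nonconstant solution, then, $R$ and $T$ are smooth everywhere. At a zero of $S$
we have $|a|=|f|>0$, and the strong maximum principle applied to
Eq.~(\ref{ell}) gives $S\equiv0$. In that case $R$ has unit modulus and is
holomorphic by Eq.~(\ref{ratio}), so it is a constant phase. The same holds for
$\tilde S$ and $T$. We have proved the following.

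\medskip\noindent
(A) \emph{A nonconstant solution never takes a vacuum value, and it obeys
$|D\varphi|\le|W'(\varphi)|$ and $|\Db\varphi|\le|W'(\varphi)|$. If either
bound is attained at one point, the corresponding Bogomol'nyi equation holds
everywhere.}
\medskip

We turn to stability. A solution is \emph{linearly stable} if the second
variation of the energy,
\be
Q(\eta)=\int\Bigl[|\nabla\eta|^2+|f'|^2|\eta|^2+\re(\bar ff''\eta^2)\Bigr],
\ee
is nonnegative for all complex $\eta$ of compact support. The idea of deriving
first order equations by summing second variations is known from gauge theory
and minimal surfaces \cite{bl}, and the task is to find suitable variations.
For $A$ and $B$ of compact support let $Q_2(A,B)=\frac12[Q(A+B)+Q(iA-iB)]$.
Since $\int|\nabla A|^2=\int|\Db A|^2$, we have
\be\label{Q2}
Q_2(A,B)=\int\Bigl[|\Db A|^2+|\Db B|^2+|f'|^2(|A|^2+|B|^2)
+2\re(\bar ff''AB)\Bigr].
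\ee
Let $\chi$ be real and of compact support. The fields $a+b=2\partial_x\varphi$
and $i(a-b)=2\partial_y\varphi$ solve the linearized equation, so integration by
parts gives
\be\label{zero}
Q_2(\chi a,\chi b)=\int(|a|^2+|b|^2)\,|\nabla\chi|^2 .
\ee
For a nonconstant solution we compare the pair
$(\chi a,\chi b)=(\chi a,\chi T\bar f)$ with the pair $(\chi\bar f,\chi Ta)$, in
which $a$ and $\bar f$ are exchanged. The product $AB$ is the same for both, so
the last term of Eq.~(\ref{Q2}) drops out of the difference. With
$\kappa=\Db\chi$, $g=\chi\ov{f'}$ and $q=\Db(\chi T)$ we find
\begin{align*}
\Db(\chi\bar f)&=\kappa\bar f+g\bar a, & \Db(\chi a)&=\kappa a+gf,\\
\Db(\chi Ta)&=qa+Tgf, & \Db(\chi T\bar f)&=q\bar f+Tg\bar a .
\end{align*}
For any complex $\alpha$ and $\beta$,
\[
|\alpha\bar f+\beta\bar a|^2-|\alpha a+\beta f|^2=(|\alpha|^2-|\beta|^2)\,S .
\]
The exchange therefore adds $(|\kappa|^2-|g|^2-|q|^2+|T|^2|g|^2)S$ to the
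derivative terms of Eq.~(\ref{Q2}). It adds $|g|^2(1-|T|^2)S$ to the term with
$|f'|^2$. The contributions of $g$ cancel, and with Eq.~(\ref{zero}) we arrive
at the identity
\be\label{key}
Q_2(\chi\bar f,\chi Ta)=\int(|f|^2+|b|^2)\,|\nabla\chi|^2
-\int S\,|\Db(\chi T)|^2 .
\ee

For a stable solution the left side is nonnegative. We take the usual
logarithmic cutoff, equal to $1$ for $|z|\le\rho$, to $2-\log|z|/\log\rho$ for
$\rho\le|z|\le\rho^2$, and to $0$ beyond. It has
$\int|\nabla\chi|^2=2\pi/\log\rho$. Since $S\ge0$, we obtain
\[
\int_{|z|<\rho}S\,|\Db T|^2\le\frac{4\pi\sup|f(\varphi)|^2}{\log\rho},
\]
and so $S\,\Db T\equiv0$. Suppose the solution is not BPS. By (A), $S$ and
$\tilde S$ are positive everywhere. Then $T$ is a bounded entire function,
hence a constant, and Eq.~(\ref{ratio}) gives $f'(\varphi)\equiv0$. But then
$\varphi$ is bounded and harmonic, hence constant, a contradiction. Together
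with Eq.~(\ref{square}), this proves our main result.

\medskip\noindent
(B) \emph{For a nonconstant solution the following are equivalent: it is
linearly stable; it minimizes the energy against all perturbations of compact
support; it obeys one of the Bogomol'nyi equations} (\ref{bps}).
\medskip

To describe the solutions we use the stress potential, whose convexity was
related to Modica's inequality in Ref.~\cite{smy}. Equation (\ref{eom}) implies
$\Db|f|^2=D(\bar ab)$, so there is a function $G$ with $DG=|f|^2$ and
$\Db G=\bar ab$. As $DG$ is real, $G=\nabla U$ for a real function $U$. The
Hessian of $U$ has eigenvalues $(|f|^2\pm|ab|)/2$, so $U$ is convex by (A). From
$2\,dG=|f|^2dz+\bar ab\,d\bar z$ and $2\,dW=f\,(a\,dz+b\,d\bar z)$ we also get
\be\label{short}
|dG|^2-|dW|^2=\tfrac14\,S\tilde S\,|dz|^2\ge0 .
\ee

Consider a nonconstant solution. If the Hessian of $U$ degenerates at one
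point, then by (A) both $R$ and $T$ are constant phases. The field then depends
on one coordinate $s$ and obeys $d\varphi/ds=e^{-i\xi}\bar f$. We call such a
solution a \emph{wall}. Along it, $G$ and $W$ both move on straight lines with
speed $|f|^2$. For every other nonconstant solution the Hessian is positive
definite, and $G$ is a diffeomorphism of the plane onto an open convex set
$\Omega$ (Theorem 26.5 of Ref.~\cite{roc}). In this case we introduce the
Legendre transform $U^*(p)=\sup_z[p\cdot z-U(z)]$ and establish three facts.

(i) \emph{If $z\to\infty$ with $z/|z|\to e$, every limit point of $G(z)$
maximizes $p\cdot e$ on $\ov\Omega$.} This follows on dividing the convexity
inequality $(G(z)-G(z_0))\cdot(z-z_0)\ge0$ by $|z|$, with $z_0$ arbitrary.

(ii) \emph{If $\varphi$ tends to a vacuum $v$ in an open sector, uniformly on
closed subsectors, then $G$ tends there to a point $p$, and $p\cdot z-U$ tends
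to $U^*(p)$, which is finite.} Let $\mu$ be the order of the zero of $f$ at
$v$, and let $u=|\varphi-v|^2$. Far out in a closed subsector,
\[
\Delta u\ge2|f|^2\,\re\bigl[(\varphi-v)f'/f\bigr]\ge cu^\mu .
\]
We apply Eq.~(\ref{ko}) on discs of radius proportional to $|z|$, with the
exponent $3/2$ in place of $\mu$ if $\mu=1$. It gives
$|f|^2=O(|z|^{-2-\epsilon})$ for some $\epsilon>0$, and the Hessian of $U$ obeys
the same bound. Integrating along rays and arcs, we find
$G=p+O(|z|^{-1-\epsilon})$ and $p\cdot z-U\to c_*$ for some constants $p$ and
$c_*$. The tangent planes of $U$ thus tend to $p\cdot z-c_*$. Hence
$U\ge p\cdot z-c_*$ everywhere, and $U^*(p)=c_*$.

(iii) \emph{Let $\Omega$ be a polygon with $U^*$ finite at the vertices, and
consider a side with outer unit normal $\nu$. Along a sequence $r\to\infty$,
$\varphi(z+r\nu)$ tends to a wall $\varphi_\infty$, and $G(z+r\nu)$ tends to a
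map $G_\infty$ that sweeps the open side. The second derivative of $U^*$ along
the side, at the point $G_\infty$, is $1/|f(\varphi_\infty)|^2$.} Let the side
go from $p$ to $p'$, with unit tangent $\tau$, and let $h=p\cdot\nu$. The
function $U(z+r\nu)-rh$ decreases with $r$, and it lies above both
$p\cdot z-U^*(p)$ and $p'\cdot z-U^*(p')$. It therefore tends to
$h\,\nu\cdot z+u(\tau\cdot z)$, where $u'$ increases from $p\cdot\tau$ to
$p'\cdot\tau$. This limit is a stress potential for any limit $\varphi_\infty$
of the translates. Its Hessian is degenerate and not identically zero, while a
constant solution has Hessian proportional to the identity. So $\varphi_\infty$
is a wall, and $u''=|f(\varphi_\infty)|^2>0$. Finally
$U^*(h\nu+\sigma\tau)=\sup_s[\sigma s-u(s)]$, and the second derivative of this
function of $\sigma$ is $1/u''$.

We apply these facts first to a \emph{triple junction}. By this we mean a
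solution that tends to three distinct vacua in the sectors cut out by three
rays from the origin, uniformly on closed subsectors. It is not a wall. By (ii)
and (i), $\ov\Omega$ is the convex hull of three points $p_j$ at which $U^*$ is
finite, and they are not collinear because $\Omega$ is open. By
Eq.~(\ref{short}), the map $\Psi=W\circ\varphi\circ G^{-1}$ does not increase
distances, so it extends to $\ov\Omega$. In (iii) we have
$W(\varphi_\infty)=\Psi(G_\infty)$, and both $W(\varphi_\infty)$ and $G_\infty$
move on straight lines at the same speed. Hence
$|\Psi(p_i)-\Psi(p_j)|=|p_i-p_j|$. For a convex combination
$p=\sum\lambda_jp_j$ we get
\begin{align*}
\Bigl|\Psi(p)-\sum_j\lambda_j\Psi(p_j)\Bigr|^2
&=\sum_j\lambda_j|\Psi(p)-\Psi(p_j)|^2
-\sum_{i<j}\lambda_i\lambda_j|\Psi(p_i)-\Psi(p_j)|^2\\
&\le\sum_j\lambda_j|p-p_j|^2-\sum_{i<j}\lambda_i\lambda_j|p_i-p_j|^2=0 .
\end{align*}
So $\Psi$ is an affine isometry, and Eq.~(\ref{short}) gives $S\tilde S=0$. With
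(A) we conclude:

\medskip\noindent
(C) \emph{Every triple junction is BPS.}
\medskip

It remains to find the BPS solutions. After a rotation or a reflection we may
assume that
\be\label{norm}
D\varphi=\ov{f(\varphi)} .
\ee
Then $DW=|f|^2$ and $\Db W=\bar ab$, so we can take $\nabla U=G=W(\varphi)$.
This reduction to one real function was used for three vacua in
Ref.~\cite{afwy}. We define an \emph{admissible polygon} to be an open convex
polygon $\Omega$, with corners $p_1,\dots,p_\ell$ and $\ell\ge3$, together with
a continuous function $\Phi$ on $\ov\Omega$ such that $W(\Phi(p))=p$ and
$f(\Phi(p))$ vanishes exactly at the corners. Thus $\Phi$ is a holomorphic
branch of $W^{-1}$ on $\Omega$. We write $F(p)=|f(\Phi(p))|^2$.

Let $\varphi$ obey Eq.~(\ref{norm}) and be neither a vacuum nor a wall. Then
$\Omega$ is bounded, and $\Phi=\varphi\circ G^{-1}$ is a bounded branch of
$W^{-1}$ on it. At a boundary point $p$, the limit values of $\Phi$ form a
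connected subset of the discrete set $W^{-1}(p)$, so $\Phi$ extends
continuously to $\ov\Omega$. Suppose $p$ is an exposed point of $\ov\Omega$, that
is, the only maximizer of the linear function defined by some direction $e$. By
(i), the translates $\varphi(z+re)$ tend to the constant $\Phi(p)$, which must be
a vacuum by Eq.~(\ref{norm}). A bounded set contains finitely many vacua, so
there are finitely many exposed points. They are dense among the extreme points
(Theorem 18.6 of Ref.~\cite{roc}), so $\Omega$ is a polygon with vacua at its
corners $p_j$.

By (i), $\varphi$ tends to $\Phi(p_j)$ in the sector between the outer normals
of the two sides that meet at $p_j$, uniformly on closed subsectors. By (ii),
the numbers
\be\label{cj}
c_j=U^*(p_j)
\ee
are finite. They are defined up to a common shift, as $U$ is. By (iii), the
values of $\Phi$ on an open side are the values of a wall, and so are not
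vacua. Thus $(\Omega,\Phi)$ is admissible.

These data determine the solution. Let $U_0$ and $U_1$ come from two solutions
with the same admissible polygon and the same $c_j$. Their Legendre transforms
are closed convex functions, finite on the polygon $\ov\Omega$, and hence
continuous on it (Theorem 10.2 of Ref.~\cite{roc}). By (iii), both have second
derivative $1/F$ along each side, so $w=U_1^*-U_0^*$ vanishes on the boundary.
In $\Omega$, the equation $\Delta U=F(\nabla U)$ says that the Hessians $H_0$ and
$H_1$ of the two transforms obey $\mathrm{tr}\,H_i^{-1}=F$. Subtracting, we get
\[
\mathrm{tr}\,(K\,\mathrm{Hess}\,w)=0,\qquad
K=\int_0^1\bigl[(1-\lambda)H_0+\lambda H_1\bigr]^{-2}d\lambda>0 .
\]
The maximum principle gives $w=0$, so the two solutions coincide.

We now construct a solution for any admissible polygon and any real $c_j$. We
follow the barrier scheme of Ref.~\cite{afwy}, including its treatment of the
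range of $\nabla U$. The barriers used there rely on the circumcircle of a
triangle and on simple vacua, so we need different ones.

Since $|\nabla F|=2|f'(\Phi)|$, the function $F$ is Lipschitz. We extend it to a
bounded Lipschitz function on the plane by composing it with the nearest point
projection onto $\ov\Omega$. Near a corner where $f$ has a zero of order $\mu_j$,
$F$ is comparable to $|p-p_j|^{2\mu_j/(\mu_j+1)}$. If $\mu=\max\mu_j$ and $d(p)$
is the distance to the nearest corner, it follows that
\be\label{low}
F(p)\ge c\,d(p)^{2\mu/(\mu+1)},\qquad p\in\ov\Omega ,
\ee
for some $c>0$. Each function $L_j=p_j\cdot z-c_j$ solves
$\Delta U=F(\nabla U)$, and $L=\max_jL_j$ will be the lower barrier. We define
the upper barrier $Y>L$ implicitly by
\be
\sum_j\sigma_j^{\delta}=1,\qquad \sigma_j=\frac M{M+Y-L_j},\qquad
\delta=\frac2\mu ,
\ee
with $M>0$ a constant. The sum decreases strictly with $Y$, so $Y$ is well
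defined and smooth, and $Y-L$ is bounded. Along a ray inside the $j$th sector,
$\sigma_i\to0$ for $i\ne j$, so that $Y-L_j\to0$. Differentiating twice we find
\be
\nabla Y=\sum_j\lambda_jp_j,\qquad
\Delta Y=\frac{1+\delta}M\sum_j\lambda_j\sigma_j|\nabla Y-p_j|^2,\qquad
\lambda_j=\frac{\sigma_j^{1+\delta}}{\sum_i\sigma_i^{1+\delta}}
\ge\sigma_j^{1+\delta}.
\ee
Let $p_i$ be the corner nearest to $\nabla Y$, at distance $d$. There is a vector
$e$ with $(p_j-p_i)\cdot e\ge1$ for all $j\ne i$, so $\lambda_j\le|e|\,d$ for
these $j$. Hence
\[
\Delta Y\le\frac CM\bigl(d^2+d^{(2+\delta)/(1+\delta)}\bigr),
\]
with $C$ independent of $M$. Here $d$ is bounded, and both exponents exceed
$2\mu/(\mu+1)$, the second being $(2\mu+2)/(\mu+2)$. By Eq.~(\ref{low}) we can
fix $M$ so large that $\Delta Y\le F(\nabla Y)$.

On any disc, the equation $\Delta U=F(\nabla U)$ with boundary value $Y$ has a
solution, by Schauder's fixed point theorem, because $F$ is bounded. Since $F$
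is Lipschitz, the comparison principle places this solution above each $L_j$
and below $Y$. We let the radius grow and use interior estimates to obtain a
solution on the plane with $L\le U\le Y$. Its first and second derivatives are
bounded and uniformly H\"older continuous.

We must check that $\nabla U\in\Omega$. Let $h(e)=\max_jp_j\cdot e$. The bounded
function $u=U(z+e)-U(z)$ obeys $|\Delta u|\le C|\nabla u|$. In a suitable limit
of translates of $U$, with constants subtracted, $u$ attains its supremum and is
therefore constant. Adding $k$ consecutive increments and using that $U-L$ is
bounded, we get $k\sup u\le k\,h(e)+C$ for all $k$. So $u\le h(e)$ for every
$e$, which means that $\nabla U\in\ov\Omega$. For an outer normal $\nu$, the
function $w=h(\nu)-\partial_\nu U\ge0$ has locally square integrable second
derivatives and obeys $|\Delta w|\le C|\nabla w|$. It does not vanish
identically, because $U-L$ is bounded. By the strong maximum principle it is
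positive, so $\nabla U\in\Omega$.

The field $\varphi=\Phi(\nabla U)$ is now smooth and bounded, and
$f\,D\varphi=\Delta U=|f|^2$, which is Eq.~(\ref{norm}). Since $U$ is convex and
$U-L_j\to0$ along rays in the $j$th sector, $\nabla U$ approaches every corner.
So $\varphi$ is not a wall, its polygon is $(\Omega,\Phi)$, and by (ii) its
constants are the given $c_j$. This completes the classification.

\medskip\noindent
(D) \emph{The solutions of Eq.}~(\ref{norm}) \emph{other than vacua and walls
are in one-to-one correspondence with admissible polygons $(\Omega,\Phi)$
together with real numbers $(c_1,\dots,c_\ell)$ modulo a common shift. Each is a
junction of $\ell$ walls, normal to the sides of $\Omega$, and maps the plane
diffeomorphically onto $\Phi(\Omega)$. Up to rotations and reflections, these
junctions and the walls are all the nonconstant linearly stable solutions.}
\medskip

A translation by $z_0$ adds $p_j\cdot z_0$ to $c_j$, so each admissible polygon
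carries exactly $\ell-3$ shape moduli. That a BPS junction covers the region
bounded by its wall trajectories exactly once was conjectured by Khan and
Moore; see the account in Ref.~\cite{afwy}, which proves it for the three-vacuum
models treated there. For the canonical kinetic term, (D) proves it in general.
It also follows that no vacuum occupies two sectors of a stable junction, and
that every nonconstant doubly periodic solution is linearly unstable. This
applies to any exact static realization of the lattices of Ref.~\cite{saf},
although the instability may be very slow when the cells are large.

As examples we take the $Z_N$ models of Ref.~\cite{bms},
\be
W=\frac{\varphi^{n+1}}{n+1}-\frac{\varphi^{N+n+1}}{N+n+1},\qquad
N\ge2,\quad n\ge0 .
\ee
The vacua are the roots of unity $v^k=e^{2\pi ik/N}$ and, for $n\ge1$, the
origin, with multiplicity $n$. At the roots of unity $|W|$ equals
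$t=N/[(n+1)(N+n+1)]$, so any admissible polygon lies in the disc $|W|<t$. On the
other hand, $|W|\ge t$ on the unit circle and on the half-lines
$\varphi^N\le-1$. These curves cut the exterior of the unit disc into $N$
regions, each with only one vacuum in its closure. Hence $\Phi(\Omega)$ lies in
the unit disc. There we can write
\be
W=\zeta^{n+1},\qquad
\zeta=\varphi\left[\frac1{n+1}-\frac{\varphi^N}{N+n+1}\right]^{1/(n+1)} .
\ee
By Rouch\'e's theorem, $\zeta$ takes each value of modulus less than
$r_0=t^{1/(n+1)}$ exactly once in the unit disc. It maps the radius that ends at
$v^k$ onto the radius that ends at $r_0v^k$.

For $n=0$ we have $\zeta=W$, so every set of three or more vacua defines exactly
one admissible polygon. There are $2^N-1-N(N+1)/2$ families of junctions. They
realize all the candidates listed by Binosi and ter Veldhuis, which proves their
conjecture \cite{bv}. For $N=3$, (B) and (C) show that the minimizing junction
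of Ref.~\cite{afwy} is, up to rigid motions, the only stable solution that is
not one-dimensional, and also the only triple junction. For $N=4$ there are four
triple junctions and one family of quadruple junctions, with the one modulus
suggested by the long distance picture of Ref.~\cite{cht}. The eight-wall
junction of Ref.~\cite{bv} visits each vacuum twice, so it cannot be linearly
stable in the infinite plane.

For $n\ge1$, the only zero of $W$ in the unit disc is a vacuum. An admissible
polygon must therefore have $W=0$ either as a corner or outside its closure. In
both cases it lies in a sector of opening less than $\pi$, on which $\zeta$ is a
branch of $W^{1/(n+1)}$. The admissible polygons thus correspond to the sets of
three or more vacua, with or without the origin, whose members on the unit
circle lie on an arc shorter than $\pi/(n+1)$. Combining the two cases, stable
junctions exist if and only if
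\be
N>2(n+1).
\ee
For $N\le2(n+1)$ every nonconstant stable solution is a flat wall. The same
reasoning applies to the segment traced by $W$ along a wall. It shows that for
$n\ge1$, $k$th neighbours on the circle are joined by a wall only if
$2k(n+1)<N$. In particular, the first neighbour sector quoted in
Ref.~\cite{bms} for $N=6$ and $n=2$ contains no single wall.

The factorization found for flat walls thus extends to the plane, where it
holds precisely for the stable nonconstant solutions. The crossing walls of
Ref.~\cite{dfp} give a non-BPS solution with four sectors for $N=2$ and $n=0$,
so stability cannot be dropped from (B), and three cannot be replaced by four
in (C). Constants must be excluded from (B), because for $n=0$ and $N\ge3$ the
field $\varphi=0$ has $Q\ge0$ and is not a vacuum. Our proofs use a single
complex field with canonical kinetic term, and with more fields non-BPS states
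occur already among flat walls \cite{bms}. They also use the two dimensions of
space, in Eq.~(\ref{ell}) and in Eq.~(\ref{key}) with its cutoff. We leave open
the case of solutions that depend on three coordinates.

\end{document}
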